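\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Lie}{Lie}

\title{Chromatic number of algebraic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Euclidean plane has finite chromatic number, while spacetime does not. We identify the reason, for every orbit $O\subseteq\Q^d$ of a connected linear algebraic group. Every finite colouring of $\Q^d$ has a monochromatic pair with difference in $O$ if and only if every real or $p$-adic linear form that is bounded on $O$ vanishes on $O$. The same condition characterises the density version. More generally, the chromatic number of the Cayley graph generated by $O$ equals the measurable chromatic number of an explicit locally compact completion.

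For quadratic forms over number fields, this gives a Hasse principle for the Hadwiger-Nelson problem. We deduce that $\chi(\Q(\sqrt2)^3)=\chi(\R^3)$, proving a conjecture of Davies, and that no single-distance graph on $\Q^3$ has chromatic number $3$, answering a question of Benda and Perles from the 1970s.
\end{abstract}

\section{Introduction}

The Hadwiger-Nelson problem is to find $\chi(\R^2)$, the fewest colours with which the plane can be coloured so that points at distance $1$ differ in colour. The answer is now known to be $6$ or $7$~\cite{OpenAI}. Kosheleva and Kreinovich~\cite{KK} asked the same question for spacetime, where the unit circle is replaced by the hyperbola $x^2-y^2=1$, and Madore~\cite{Madore} considered it for quadratic forms over arbitrary fields. Using a theorem of Graham~\cite{Graham}, Davies~\cite{spacetime} showed that no finite number of colours suffices for spacetime, even for its rational points. He conjectured a density version, which was proved by Goswami and Liu~\cite{GL}.

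The circle and the hyperbola are both orbits of algebraic groups. We call $O\subseteq\Q^d$ an \emph{algebraic orbit} if $O=G(\Q)s$, where $s\ne0$ and $G\le \mathrm{GL}_d$ is a connected algebraic group defined over $\Q$. By restriction of scalars, this includes orbits over all number fields. Examples are spheres and hyperboloids, the elements of norm $1$ in a number field, the matrices of determinant $1$, and conjugacy classes of matrices. We determine which algebraic orbits behave like the hyperbola. For a place $v$ of $\Q$, we write $\Q_v$ for the completion, which is $\R$ or some $\Q_p$.

\begin{theorem}\label{criterion}
For an algebraic orbit $O\subseteq\Q^d$, the following are equivalent.
\begin{enumerate}[(i)]
\item Every finite colouring of $\Q^d$ has a monochromatic pair $x,x'$ with $x-x'\in O$.
\item For every $\epsilon>0$ there is a positive integer $N$ such that every subset of $\Z^d$ of upper density greater than $\epsilon$ contains a pair $x,x'$ with $(x-x')/N\in O$.
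\item For every place $v$, every linear map $\Q^d\to\Q_v$ that is bounded on $O$ vanishes on $O$.
\end{enumerate}
\end{theorem}

For general difference sets, colouring statements do not imply density statements~\cite{Kriz}. Earlier results in the direction of Theorem~\ref{criterion} rely on split tori~\cite{spacetime,GL}, on rational unipotent elements~\cite{BuF}, or on semisimple groups without compact factors~\cite{BB}. None of these is available in the following example.

\begin{corollary}\label{norm}
Let $L\ne\Q$ be a number field. Every finite colouring of $L$ has a monochromatic pair $x,x'$ with $N_{L/\Q}(x-x')=1$ if and only if every place of $\Q$ has at least two places of $L$ above it.
\end{corollary}

The field $\Q(\sqrt{13},\sqrt{17})$ satisfies this condition. Its norm form therefore has infinite chromatic number, although unlike spacetime it has no non-zero null vector.

Theorem~\ref{criterion} is the extreme case of an exact formula. Let $V$ be the span of $O$, and let $B_v$ be the space of linear forms on $V\otimes\Q_v$ that are bounded on $O$. Write $\A$ for the ad\`eles of $\Q$. Let $\overline V$ and $\overline O$ be the closures of the images of $V$ and $O$ in the locally compact group
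\[
V(\A)\big/\{x : y(x_v)=0 \text{ for every place $v$ and every } y\in B_v\}.
\]
So at each place we keep only the directions in which $O$ is bounded. We write $\chi_f$ for the fractional chromatic number, and $\chi_m$ for the chromatic number with Haar measurable colour classes. Our main result is the following.

\begin{theorem}\label{main}
For every algebraic orbit $O$ with span $V$,
\[
\chi(\Cay(V,O))=\chi(\Cay(\overline V,\overline O))=\chi_m(\Cay(\overline V,\overline O))
\quad\text{and}\quad
\chi_f(\Cay(V,O))=\chi_f(\Cay(\overline V,\overline O)).
\]
\end{theorem}

For the hyperbola, $\Cay(\overline V,\overline O)$ is a single vertex with a loop. For the unit sphere in $\Q^d$ with $d\ge5$, it is the unit distance graph of $\R^d$, and we recover the recent theorem of Davies~\cite{obstructions} that $\chi(\Q^d)=\chi(\R^d)=\chi_m(\R^d)$. The equality $\chi(\R^d)=\chi_m(\R^d)$ is also known for $d=4$~\cite{obstructions}, $d=2$~\cite{OpenAI} and $d=3$~\cite{KKV}. These theorems on Euclidean spheres are the closest precedents for Theorem~\ref{main}.

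For a quadratic form $q$ in $n$ variables over a field $F$, let $\mathcal G(F^n,q)$ be the graph on $F^n$ in which $x,x'$ are adjacent if $q(x-x')=1$. In a \emph{product} of graphs, two vertices are adjacent if they are adjacent in every coordinate. The empty product is a loop.

\begin{theorem}\label{hasse}
Let $q$ be a non-degenerate quadratic form in $n\ge2$ variables over a number field $K$, and suppose that $q$ represents $1$. Let $\Sigma$ be the set of places $w$ of $K$ such that $q$ is anisotropic over $K_w$. Then $\mathcal G(K^n,q)$ and $\prod_{w\in\Sigma}\mathcal G(K_w^n,q)$ have the same chromatic number and the same fractional chromatic number.
\end{theorem}

We give two applications. Davies~\cite{obstructions} showed that $\chi(\Q(\sqrt m)^4)=\chi(\R^4)$ for some $m$, and conjectured the same in dimension $3$. We find all such $m$ in both dimensions.

\begin{theorem}\label{quadratic}
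Let $n\in\{3,4\}$ and let $m>1$ be squarefree. Then $\chi(\Q(\sqrt m)^n)=\chi(\R^n)$ if and only if $m\not\equiv1\pmod 8$.
\end{theorem}

Benda and Perles~\cite{BP} asked whether forbidding a single distance in $\Q^3$ can give chromatic number exactly $3$ (see~\cite{JN} for the history and for partial results). Up to scaling, the next theorem covers every distance that occurs in $\Q^3$, so the answer is no. The new part is the lower bound for even $r$.

\begin{theorem}\label{benda}
Let $r$ be a squarefree positive integer that is a sum of three rational squares. The graph on $\Q^3$ joining points at distance $\sqrt r$ has chromatic number $2$ if $r$ is odd, and $4$ if $r$ is even.
\end{theorem}

As in~\cite{OpenAI,KKV}, we pass to a stationary random colouring, project onto its continuous part, and sample. A general group $G(\Q)$ is not amenable, so we cannot average over it. Instead we choose a random colouring of least energy, and show that it is already continuous.

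The main ingredient is a rigidity theorem for measures invariant under the rational points of an arbitrary torus (Proposition~\ref{torus}). Its proof adapts an averaging argument of Host~\cite{Host}, together with the idea that polynomially many symmetries force positive entropy~\cite{BL,EF}. Related classifications are due to Einsiedler and Lindenstrauss~\cite{EL} under an entropy hypothesis, Bekka and Francini~\cite{BeF} for groups generated by rational unipotents, Bj\"orklund and Fish (see~\cite{GL}) in the split case, and OpenAI~\cite{OpenAI} for the group of all algebraic rotations of the plane. For semisimple groups we use Ratner's theorem, through the usual suspension construction. Our proof gives no bound on $N$ in Theorem~\ref{criterion}.

When $n\ge3$, the set $\Sigma$ is finite. Theorem~\ref{hasse} and Zhu's fractional version of Hedetniemi's conjecture~\cite{Zhu} then give $\chi_f(\mathcal G(K^n,q))=\min_w\chi_f(\mathcal G(K_w^n,q))$. Hedetniemi's conjecture is false in general~\cite{Shitov}, but we expect it to hold for these graphs.

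\begin{conjecture}
In the setting of Theorem~\ref{hasse}, $\chi(\mathcal G(K^n,q))=\min_w\chi(\mathcal G(K_w^n,q))$.
\end{conjecture}

Section~\ref{prelims} contains the tools we need, including the results on tori and semisimple groups. We prove Theorems~\ref{criterion} and~\ref{main} and Corollary~\ref{norm} in Section~\ref{proof}, and the results on quadratic forms in Section~\ref{forms}.

\section{Preliminaries}\label{prelims}

For a subset $O$ of an abelian group $V$, the graph $\Cay(V,O)$ joins $x$ to $x'$ when $x-x'\in O\cup-O$. For a finite graph, $\chi_f$ is the least $t$ such that some random independent set contains each vertex with probability at least $1/t$. For an infinite graph, it is the supremum over finite subgraphs. Both $\chi$ and $\chi_f$ are monotone under homomorphisms, and are infinite if there is a loop.

For a finite set $S$ of places, we write $\A=\Q_S\times\A^S$, where $\Q_S=\prod_{v\in S}\Q_v$. Let $\psi$ be the standard character of $\A/\Q$. Let $V$ be a finite-dimensional $\Q$-vector space with dual space $Y$. The Pontryagin dual of the discrete group $V$ is the compact group $X=Y(\A)/Y$. Here $y\in Y(\A)$ gives the character $\xi(x)=\psi(\langle y,x\rangle)$, and we call $y$ a \emph{lift} of $\xi$. We use the same notation for a subset of $Y(\A)$ and its image in $X$. A group acting linearly on $V$ acts on $Y$ and on $X$, with $(g\xi)(x)=\xi(g^{-1}x)$. Superscripts such as $Y^G$ denote fixed vectors.

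Measures on $X$ are finite, positive and Borel, and $\widehat\nu(x)=\int\xi(x)\,d\nu(\xi)$. We need two definitions.
\begin{itemize}
\item For an algebraic group $G$ acting on $V$, a character is \emph{$G$-bounded} if it has a lift $y$ such that $G(\Q_v)y_v$ is bounded for every $v$. Such $y$ form a closed subgroup of $Y(\A)$, so the $G$-bounded characters form a $\sigma$-compact subgroup of $X$.
\item A measure $\nu$ is \emph{diffuse} if there are weights $c_W\ge0$, indexed by the countably many proper subspaces $W$ of $V$, such that $\sum_Wc_W<\infty$ and $|\widehat\nu(x)|\le\sum_{W\ni x}c_W$ for all $x\in V$.
\end{itemize}
Diffuse measures will often arise as follows. Let $\mu_n$ be probability measures on a group acting on a set that carries $\nu$. Suppose that for almost every $\xi$ there is a proper subspace $W(\xi)$, depending measurably on $\xi$, such that
\begin{equation}\label{cancel}
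\int(g\xi)(x)\,d\mu_n(g)\longrightarrow0\qquad\text{for all }x\notin W(\xi).
\end{equation}
Then every weak limit point of $\mu_n*\nu$ is diffuse, with $c_W=\nu\{\xi:W(\xi)=W\}$.

We use the following standard facts. For the first three, see~\cite{PR}.
\begin{enumerate}[(F1)]
\item A connected linear algebraic group $G$ over $\Q$ is unirational, so $G(\Q)$ is Zariski dense. It has a decomposition $G=R\rtimes HT$ over $\Q$, where $R$ is unipotent, $H$ is connected and semisimple, and $T$ is a torus commuting with $H$. The group $H(\Q_v)T(\Q_v)$ has finite index in $(HT)(\Q_v)$. Both $H$ and $T$ split over $\Q_p$ for infinitely many $p$.
\item For a torus $T$ and a finite set $S$, the closure of $T(\Q)$ in $T(\Q_S)$ is open and has finite index.
\item (Strong approximation.) If $H$ is connected, semisimple and split over $\Q_p$, then the closure of $H(\Q)$ in $H(\A^{\{p\}})$ contains every one-parameter unipotent subgroup of $H(\Q_v)$, for every $v\ne p$.
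\item (Weyl differencing.) Let $F$ be $\Q$ or $\Q_v$, and let $\theta_1,\dots,\theta_m$ be characters of $F$, not all trivial. The averages of $\prod_j\theta_j(t^j)$ tend to $0$, along a F{\o}lner sequence if $F=\Q$ and along growing balls if $F=\Q_v$.
\end{enumerate}

We also need Ratner's equidistribution theorem, in the arithmetic form given by Tomanov.

\begin{theorem}[Ratner~\cite{Ratner}, Tomanov~\cite{Tomanov}]\label{ratner}
Let $\mathbf G$ be a linear algebraic group over $\Q$, let $S=\{\infty,p\}$, and let $\Delta$ be an $S$-arithmetic lattice in $\mathbf G(\Q_S)$. Let $U=\{u(t):t\in\Q_p\}$ be a one-parameter unipotent subgroup of $\mathbf G(\Q_p)$, and let $g\in\mathbf G(\Q_S)$. Then there are a $\Q$-subgroup $P\le\mathbf G$ and a finite index subgroup $P'\le P(\Q_S)$ containing $g^{-1}Ug$ with the following property. The set $gP'\Delta/\Delta$ is closed and carries a $gP'g^{-1}$-invariant probability measure, and the points $u(t)g\Delta$ with $|t|_p\le p^n$ equidistribute for this measure as $n\to\infty$.
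\end{theorem}

We begin with three lemmas on tori. The first says that a large Fourier coefficient forces part of a measure to meet each coset of $Y(\Q_S)$ in a bounded set.

\begin{lemma}\label{thin}
Let $T$ be a torus acting on $V$ with $V^T=0$, and suppose that $T(\Q)x$ spans $V$. Let $\nu$ be a probability measure on $X$, and let $\delta>0$ be such that
\[
\int\Big|\int\xi(ux)\,d\mu(u)\Big|\,d\nu(\xi)\ge\delta
\]
for every finitely supported probability measure $\mu$ on $T(\Q)$. Then for every finite set $S$ of places there is a compact $C\subseteq X$ with $\nu(C)>0$ such that $\{t\in Y(\Q_S):\xi+t\in C\}$ is bounded for every $\xi\in X$.
\end{lemma}

\begin{proof}
By (F2), there is an absolutely continuous probability measure $\lambda$ on $T(\Q_S)$ with compact support in the closure of $T(\Q)$. For $t\in Y(\Q_S)$, let $\Phi(t)=\int\psi(\langle t,ux\rangle)\,d\lambda(u)$. The tangent spaces to the orbit $Tx$ span $\Lie(T)V=V$. So, with $d=\dim V$, the map $(u_1,\dots,u_d)\mapsto\sum_iu_ix$ is a submersion outside a proper subvariety of $T^d$. Hence $\Phi^d$ is the Fourier transform of an absolutely continuous measure, and $\Phi(t)\to0$ as $t\to\infty$.

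Choose finitely supported probability measures $\mu_j$ on $T(\Q)$ converging weakly to $\lambda$, and let $\phi_j(\xi)=\int\xi(ux)\,d\mu_j(u)$. For $t_1,\dots,t_N\in Y(\Q_S)$ and suitable unimodular $c_i$, Cauchy-Schwarz gives
\[
\Big(\sum_i|\phi_j(\xi+t_i)|\Big)^2
=\Big|\int\xi(ux)\sum_ic_i\psi(\langle t_i,ux\rangle)\,d\mu_j(u)\Big|^2
\le\sum_{i,i'}|\phi_j(t_i-t_{i'})|.
\]
By weak compactness in $L^2(\nu)$ and Mazur's lemma, there are convex combinations $h_j$ of $\{|\phi_i|:i\ge j\}$ that converge almost everywhere. Let $h=\liminf h_j$. Then $\int h\,d\nu\ge\delta$, and for every $\xi$ and all $t_1,\dots,t_N$,
\[
\Big(\sum_ih(\xi+t_i)\Big)^2\le\sum_{i,i'}|\Phi(t_i-t_{i'})|.
\]
If $\{t:h(\xi+t)\ge\delta/2\}$ were unbounded, we could choose $N$ points in it so far apart that the right side is at most $N+1$. This fails for large $N$. So any compact subset of $\{h\ge\delta/2\}$ of positive measure will do.
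\end{proof}

The second lemma turns this into a zero entropy statement.

\begin{lemma}\label{heavy}
Let $\nu$ be a probability measure on $X$, let $\infty\in S$, and let $C$ be as in the conclusion of Lemma~\ref{thin}. Let $a\in\mathrm{GL}(V)$ preserve $\nu$ and generate a relatively compact subgroup of $\mathrm{GL}(V(\A^S))$. Then for every $\eta>0$ there is a compact $D\subseteq Y(\A)$ such that a set of $\xi$ of positive measure satisfies
\begin{equation}\label{bowen}
\nu\big(\xi+(D\cap a^{-n}D)\big)>e^{-\eta n}\qquad\text{for all large }n.
\end{equation}
\end{lemma}

\begin{proof}
Give $Y(\Q_S)$ a maximum norm, and let $\kappa\ge1$ bound the operator norm of $a$. There is an integer $b$ such that, for every $r>0$, every set of diameter at most $\kappa r$ is covered by $b$ closed sets of diameter less than $r$. Choose $\epsilon>0$ so that $\sum_{j\le\epsilon n}\binom nj b^j=O(e^{\eta n/2})$.

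Let $\Omega=\bigcup_{j\in\Z}a^jC$. Some finite union $C'$ of the sets $a^jC$ has $\nu(\Omega\setminus C')<\epsilon\nu(\Omega)$. The $\sigma$-compact sets
\[
\{\xi\in C':\xi+t\in C'\text{ for some }t\in Y(\Q_S)\text{ with }\|t\|\ge r\}
\]
decrease to the empty set as $r\to\infty$. So there are $r>0$ and a compact $E\subseteq C'$ such that $\nu(\Omega\setminus E)<\epsilon\nu(\Omega)$, and $E-E$ contains no $t\in Y(\Q_S)$ with $\|t\|\ge r$. By compactness, there is an $a$-invariant compact open subgroup $M\le Y(\A^S)$ such that
\begin{equation}\label{gap}
E-E\quad\text{is disjoint from}\quad\{t:r\le\|t\|\le\kappa r\}\times M.
\end{equation}
Let $D=\{t:\|t\|\le r\}\times M$. Cover $X$ by the images of finitely many sets $Q\subseteq Y(\A)$, each the product of a compact set of diameter less than $r$ and a coset of $M$.

Fix $Q$ and $J\subseteq\{1,\dots,n\}$. Let $Q_J$ be the set of $y\in Q$ such that $a^jy$ maps into $E$ for every $j\in\{1,\dots,n\}\setminus J$. We cover $Q_J$ by at most $b^{|J|}$ compact pieces, so that any two points $y,y'$ of one piece satisfy $\|a^j(y-y')_S\|<r$ for $0\le j\le n$. Suppose that this has been arranged up to time $j-1$, so that $\|a^j(y-y')_S\|\le\kappa r$. If $j\notin J$, then~\eqref{gap} gives the inequality at time $j$. If $j\in J$, we obtain it by dividing each piece into $b$ parts.

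As $Q$ and $J$ vary with $|J|\le\epsilon n$, we get $O(e^{\eta n/2})$ pieces. Call a piece \emph{light} if its image has measure at most $e^{-\eta n}$. By the Borel-Cantelli lemma, almost every $\xi$ lies in a light piece for only finitely many $n$. By the pointwise ergodic theorem on $\Omega$, for a set of $\xi$ of positive measure the times $j$ with $a^j\xi\notin E$ have density less than $\epsilon$. For all large $n$, almost every such $\xi$ therefore lies in a piece that is not light. This piece is contained in $\xi+(D\cap a^{-n}D)$.
\end{proof}

An irreducible representation of a torus $T$ over $\Q$ can be identified with a number field $L$, on which $T(\Q)$ acts by multiplication. Then $X=\A_L/L$. We identify elements of $T(\Q)$ with the elements of $L^\times$ by which they act on $X$, and we normalise absolute values so that the product formula holds.

\begin{lemma}\label{diophantine}
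Let $T$ act irreducibly and non-trivially on $L$, and let $\nu$ be a $T(\Q)$-invariant probability measure on $\A_L/L$. Let $a\in T(\Q)$ satisfy $|a|_w>1$ for a finite place $w$ of $L$. There is $\eta>0$ such that, for every compact $D\subseteq\A_L$, every $\xi$ satisfying~\eqref{bowen} has a lift $y$ with $y_w=0$.
\end{lemma}

\begin{proof}
Let $\rho=|a|_w$ and $D_n=D\cap a^{-n}D$. Elements of $D_n$ have $w$-adic size $O(\rho^{-n})$. Choose a positive integer $k$ such that $kD$ is integral at all finite places. Since $T$ is unirational, there are $P,Q\in\mathcal O_L[t]$ with $P/Q$ non-constant such that $P(m)/Q(m)$ lies in the image of $T(\Q)$ for all large integers $m$. This gives at least $e^{\eta n}$ distinct elements $u$ with $m=O(e^{\eta n})$.

For large $n$, the sets $u(\xi+D_n)$ each have measure greater than $e^{-\eta n}$, so two of them meet. Say $u(\xi+b)=u'(\xi+b')$, where $b,b'\in D_n$ and $u\ne u'$ come from $m,m'$. Then
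\[
y_n=\frac{u'b'-ub}{u-u'}
\]
is a lift of $\xi$. Let $z_n=k\big(P(m)Q(m')-P(m')Q(m)\big)$, a non-zero element of $\mathcal O_L$. We have
\[
z_ny_n=P(m')Q(m)\,kb'-P(m)Q(m')\,kb.
\]
So $z_ny_n$ is integral at all finite places, and $|z_ny_n|_w=O(\rho^{-n})$. The archimedean coordinates of $z_n$ and $z_ny_n$ are $O(e^{c\eta n})$, where $c=\deg P+\deg Q$.

Choose $\eta$ with $2c[L:\Q]\eta<\log\rho$. This choice does not depend on $D$. The element $z_nz_{n+1}(y_n-y_{n+1})$ lies in $\mathcal O_L$, has $w$-adic size $O(\rho^{-n})$, and has conjugates of size $O(e^{2c\eta n})$. By the product formula, it is zero for large $n$. So $y_n$ is eventually equal to a fixed lift $y$. Finally, $|y|_w=O(\rho^{-n}|N_{L/\Q}(z_n)|)$, which tends to $0$.
\end{proof}

\begin{proposition}\label{torus}
Let $T$ be a torus over $\Q$ acting on $V$. Every $T(\Q)$-invariant measure $\nu$ on $X$ that gives no mass to the $T$-bounded characters is diffuse.
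\end{proposition}

\begin{proof}
Since $V$ is a semisimple $T$-module, each $\xi$ has a largest submodule $W(\xi)$ on which its restriction is $T$-bounded. The function $W(\xi)$ is Borel, $T(\Q)$-invariant and takes countably many values, and $W(\xi)\ne V$ almost everywhere. So we may assume that $\nu$ is a probability measure with $W(\xi)=W$ almost everywhere, and it is enough to show that $\widehat\nu(x)=0$ for $x\notin W$.

Suppose not. Write $x=x_0+x'$ with $x_0\in V^T$ and $x'\in\Lie(T)V$. By invariance, for every finitely supported probability measure $\mu$ on $T(\Q)$,
\[
0<|\widehat\nu(x)|=\Big|\int\xi(x_0)\int\xi(ux')\,d\mu(u)\,d\nu(\xi)\Big|\le\int\Big|\int\xi(ux')\,d\mu(u)\Big|\,d\nu(\xi).
\]
So Lemma~\ref{thin} applies to the span $V'$ of $T(\Q)x'$ and the image of $\nu$ on its dual. Since $V^T\subseteq W$, we have $x'\notin W$. Hence $V'$ has a non-trivial irreducible submodule $L\not\subseteq W$. The image $\nu_L$ of $\nu$ on $\A_L/L$ gives no mass to the $T$-bounded characters.

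Let $F$ be a Galois number field splitting $T$, and let $p$ split completely in $F$. Let $z$ generate a positive power of a prime $\mathfrak p$ of $F$ above $p$. Take a weight $\alpha$ of $T$ on $L$ and a cocharacter $\beta$ with $\langle\alpha,\beta\rangle\ne0$, and put
\[
a=\prod_{\tau\in\mathrm{Gal}(F/\Q)}\tau(\beta(z))\in T(\Q).
\]
The eigenvalues of the semisimple element $a$ are units away from $p$, so Lemma~\ref{heavy} applies to $a^{\pm1}$ with $S=\{\infty,p\}$. Also, $\alpha(a)$ is not a $\mathfrak p$-adic unit. After possibly inverting $a$, we therefore have $|a|_w>1$ for some place $w$ of $L$ above $p$.

Take $\eta$ from Lemma~\ref{diophantine}. Apply Lemmas~\ref{thin} and~\ref{heavy} to $V'$, and project~\eqref{bowen} to $\A_L/L$. We find that $\nu_L$ gives positive mass to the characters having a lift with $y_w=0$. Such a lift is unique, so we obtain a non-zero finite $T(\Q)$-invariant measure on $\{y\in\A_L:y_w=0\}$. By Poincar\'e recurrence, almost every $y$ vanishes at every place of $L$ at which $T(\Q)$ is unbounded. By (F2), the corresponding characters are $T$-bounded, a contradiction.
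\end{proof}

For semisimple groups, no invariance is needed.

\begin{proposition}\label{semisimple}
Let $H\le\mathrm{GL}(V)$ be a connected semisimple $\Q$-group that splits over $\Q_p$. Let $\nu$ be a measure on $X$ giving no mass to the characters that have a lift $y$ with $y_p$ fixed by $H$. Then the closed convex hull of $H(\Q)\nu$ contains a diffuse measure.
\end{proposition}

\begin{proof}
We may assume that $H$ is non-trivial. Let $U_0\le H(\Q_p)$ be a one-parameter unipotent subgroup that projects non-trivially to every simple factor. Its conjugates generate a Zariski dense subgroup. So a given proper algebraic subgroup of $H$ contains $hU_0h^{-1}$ for only a Haar null set of $h$. By countability and Fubini's theorem, there is a conjugate $U=\{u(t)\}$ with two properties: it lies in no proper $\Q$-subgroup of $H$, and for almost every $\xi$, no lift $y$ of $\xi$ has $y_p$ fixed by $U$.

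Fix such a $\xi$ and a lift $y$. Let $S=\{\infty,p\}$, view $H\ltimes Y$ as a group of affine maps of $Y$, and let $g$ be translation by $y_S$. Let $P_0$ be the smallest $\Q$-subgroup of $H\ltimes Y$ containing $g^{-1}Ug$. It projects onto $H$, so $Y_0=P_0\cap Y$ is an $H$-invariant subspace. Changing the lift conjugates $P_0$ by a rational translation, so $Y_0$ depends only on $\xi$. The dependence is Borel because there are only countably many $\Q$-subgroups. If $Y_0=0$, then $P_0$ is semisimple and so fixes a rational point $z\in Y$. Then $U$ fixes $y_p+z$, which is impossible. Hence $W(\xi)=Y_0^\perp$ is a proper subspace of $V$.

Let $\Lambda$ be a $\Z[1/p]$-lattice in $Y$, and let $\Gamma$ be its stabiliser in $H(\Q)$. Fix a continuous compactly supported $\varphi\ge0$ on $H(\Q_S)$ with $\varphi(1)>0$. Let $\mu_n$ be the probability measure on $\Gamma$ with $\mu_n(\gamma)$ proportional to $\int_{|t|_p\le p^n}\varphi(u(t)\gamma^{-1})\,dt$. We verify~\eqref{cancel}.

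Let $x\notin W(\xi)$. Choose a positive integer $m$ such that $\psi(\langle\cdot,x\rangle)$ is trivial on the closure of $m\Lambda$ in $Y(\A^S)$. Choose the lift $y$ so that its component in $Y(\A^S)$ lies in this closure. The group $\Delta=\Gamma\ltimes m\Lambda$ is an $S$-arithmetic lattice, and
\[
F_x(hz\Delta)=\sum_{\gamma\in\Gamma}\varphi(h\gamma^{-1})\,\psi(\langle\gamma z,x\rangle)\qquad\big(h\in H(\Q_S),\ z\in Y(\Q_S)\big)
\]
is well defined, continuous and compactly supported. We have $F_x(u(t)g\Delta)=\sum_\gamma\varphi(u(t)\gamma^{-1})(\gamma\xi)(x)$. So the integral in~\eqref{cancel} tends to $\int F_x\,d\lambda\big/\int F_0\,d\lambda$, where $\lambda$ is the limit measure in Theorem~\ref{ratner}. The denominator is positive because $g\Delta$ lies in the support of $\lambda$.

The group $P$ in Theorem~\ref{ratner} contains $P_0$. Since $Y_0(\Q_S)$ is divisible, it lies in $P'$. It commutes with $g$, so it preserves $\lambda$. Left translation by $z_0\in Y_0(\Q_S)$ multiplies each summand of $F_x$ by $\psi(\langle\gamma h^{-1}z_0,x\rangle)$. This is a non-trivial character of $z_0$, as $Y_0$ is $H$-invariant and $x\notin Y_0^\perp$. Averaging over $z_0$ in growing balls gives $\int F_x\,d\lambda=0$, as required.
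\end{proof}

\section{Proof}\label{proof}

Throughout this section $O=G(\Q)s$ spans $V$. Replacing $G$ by its image could enlarge its group of rational points, so we keep $G$ as it is. Proposition~\ref{semisimple} still applies when $H$ acts on $V$ with a kernel: in its proof, take $\Gamma$ to be an $S$-arithmetic subgroup of $H(\Q)$ preserving $\Lambda$.

Let $\Theta=\{\theta\in[0,1]^k:\sum_i\theta_i\le1\}$. A \emph{$k$-system} is a translation-invariant Borel probability measure on $\Theta^V$. Translations act on its $L^2$ space by unitary operators $U_x$. Let $f_i(\omega)=\omega(0)_i$. The \emph{mass} of the system is $\sum_i\int f_i$. Its \emph{spectral measure} is the measure $\sigma$ on $X$ with
\[
\widehat\sigma(x)=\sum_i\langle U_xf_i,f_i\rangle.
\]
Its \emph{energy} is $\sigma(X)=\sum_i\|f_i\|_2^2$, and it is \emph{proper} if $\widehat\sigma$ vanishes on $O$.

Averaging the translates of a proper $k$-colouring of $\Cay(V,O)$ gives a proper $k$-system of mass $1$. If $\chi_f(\Cay(V,O))=t<\infty$, then compactness and averaging give a proper $1$-system of mass at least $1/t$.

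The proper $k$-systems of a given mass form a compact convex set. The group $G(\Q)$ acts on this set, and energy is a continuous, affine, invariant function on it. We call a member of least energy \emph{minimal}.

Let $\mathcal B$ be a closed subgroup of $Y(\A)$, with image $Z$ in $X$. Pull back the topology of the dual group $\widehat{\mathcal B}$ to $V$, and call $f\in L^2$ \emph{$\mathcal B$-continuous} if $x\mapsto U_xf$ is continuous in this topology. The continuous characters of $V$ are exactly those in $Z$. So $f$ is $\mathcal B$-continuous if and only if its spectral measure is carried by $Z$. One direction is dominated convergence, and the other is Bochner's theorem on the closure of the image of $V$ in $\widehat{\mathcal B}$.

\begin{lemma}\label{minimal}
Let $\sigma$ be the spectral measure of a minimal system, and let $Z$ be the image of a closed subgroup $\mathcal B\le Y(\A)$. Let $\sigma'$ be the restriction of $\sigma$ to $X\setminus Z$. If the closed convex hull of $G(\Q)\sigma'$ contains a diffuse measure, then $\sigma'=0$.
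\end{lemma}

\begin{proof}
The $\mathcal B$-continuous functions form a closed translation-invariant subspace of $L^2$. It contains the constants and is closed under conjugation and $f\mapsto|f|$. So the orthogonal projection $\Pi$ onto it is a conditional expectation commuting with every $U_x$. The law $\mathbb P'$ of $(U_x\Pi f_i)_{x,i}$ is therefore a $k$-system of the same mass, with spectral measure $\sigma-\sigma'$. On $O$, the Fourier transform of this measure equals $-\widehat{\sigma'}$.

Let $\tau$ be a diffuse measure in the hull. For $x\in O$ and a proper subspace $W$, the condition $g^{-1}x\in W$ defines a proper subvariety of $G$. There are countably many such conditions, and $G(\Q)$ is Zariski dense in the irreducible variety $G$. So there is a sequence $g_n\in G(\Q)$ satisfying each of them only finitely often. Then $\widehat{g_n\tau}(x)\to0$ for every $x\in O$. Hence there are convex combinations of translates of $\sigma'$ whose Fourier transforms tend to $0$ at every point of $O$.

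Take the same convex combinations of translates of $\mathbb P'$, and pass to a limit point. This is a proper system of the original mass, with energy $\sigma(X)-\sigma'(X)$. By minimality, $\sigma'=0$.
\end{proof}

\begin{proposition}\label{bounded}
If there is a proper $k$-system of some mass, then there is one of the same mass whose spectral measure is carried by the $G$-bounded characters.
\end{proposition}

\begin{proof}
Write $G=R\rtimes HT$ as in (F1), and fix a prime $p$ at which $H$ and $T$ split. The minimal systems form a non-empty compact convex set. By the Markov-Kakutani theorem, one of them is $T(\Q)$-invariant. Let $\sigma$ be its spectral measure. We apply Lemma~\ref{minimal} in four ways.

First, by Proposition~\ref{torus} and Lemma~\ref{minimal}, almost every $\xi$ is $T$-bounded.

Second, let $A$ be a rational element of $\Lie(R)$. Suppose that $\xi$ is non-trivial on $AV$. The vectors $x$ such that $\xi$ is trivial on $\Q A^jx$ for all $j\ge1$ form a proper subspace $W(\xi)$. By (F4), averages over $\{\exp(tA):t\in\Q\}$ satisfy~\eqref{cancel}. So Lemma~\ref{minimal}, with $\mathcal B=(AV)^\perp(\A)$, shows that almost every $\xi$ is trivial on $AV$. Letting $A$ run through a basis, we see that almost every $\xi$ has a lift in $Y^R(\A)$.

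Third, by Proposition~\ref{semisimple} and Lemma~\ref{minimal}, almost every $\xi$ has a lift $y$ with $y_p$ fixed by $H$. Write $Y=Y^H\oplus Y'$ as an $H$-module. Then $\sigma$ is carried by the injective image in $X$ of
\[
\big(Y^H(\A)/Y^H\big)\times Y'(\A^{\{p\}}).
\]
The action of $H(\Q)$ on this space extends to a continuous action of $H(\A^{\{p\}})$.

Fourth, let $v\ne p$, and let $\{u(t)\}$ be a one-parameter unipotent subgroup of $H(\Q_v)$. Let $\mathcal B$ consist of the $y$ with $y_p$ fixed by $H$ and $y_v$ fixed by every $u(t)$. Let $\sigma'$ be the corresponding restriction of $\sigma$. By (F3) and dominated convergence, every $u(t)\sigma'$ lies in the closure of $H(\Q)\sigma'$. For $\sigma'$-almost every $\xi$, with $y$ as in the third step, the polynomial $\langle u(t)y_v,x\rangle$ is non-constant for $x$ outside a proper subspace of $V$. By (F4), averaging over $t$ gives~\eqref{cancel}, so $\sigma'=0$.

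Finitely many such subgroups cut out the common fixed space of all of them. The $\Q_v$-isotropic simple factors of $H$ act trivially on this space, and the anisotropic factors have compact groups of $\Q_v$-points. So for almost every $\xi$, the lift $y$ from the third step has $H(\Q_v)y_v$ bounded for every $v$.

It remains to find a single lift with all these properties. Let $y'$ be a lift showing that $\xi$ is $T$-bounded. Since $T$ splits at $p$, it fixes $y'_p$. Decompose $Y=Y_1\oplus\dots\oplus Y_m\oplus Y''$ as an $HT$-module, where the $Y_i$ are irreducible with sum $Y^R$. By the second step, we may take the component of our lift in $Y''$ to be $0$. If $H$ acts trivially on $Y_i$, we take the component of $y'$ there. Otherwise, if $T$ acts trivially, we take the component of $y$. In the remaining case $Y_i^H=Y_i^T=0$, so both components vanish at $p$. They differ by a rational vector, so they are equal, and we take their common value.

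The resulting lift is fixed by $R$, and at each place it has bounded orbits under the commuting groups $H(\Q_v)$ and $T(\Q_v)$. By (F1), $\xi$ is $G$-bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The map $V\to\overline V$ is a graph homomorphism. So it is enough to bound $\chi_m$ and $\chi_f$ of the completed graph by $\chi$ and $\chi_f$ of $\Cay(V,O)$, when these are finite.

Let $\mathcal B=\{y\in Y(\A):y_v\in B_v\text{ for all }v\}$. Its image contains every $G$-bounded character, and $\overline V$ is the closure of the image of $V$ in $\widehat{\mathcal B}$. In a system given by Proposition~\ref{bounded}, each map $x\mapsto U_xf_i$ therefore extends continuously to $\overline V$. The functions $U_xf_i$ with $x\in\overline V$ take values in $[0,1]$, have sum at most $1$, and have the same means as the $f_i$. Moreover,
\begin{equation}\label{disjoint}
U_xf_i\cdot U_{x'}f_i=0\quad\text{almost surely, whenever }x-x'\in\overline O.
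\end{equation}

Start with a proper $1$-system of mass at least $1/t$, where $t=\chi_f(\Cay(V,O))$. For finite $F\subseteq\overline V$, the random set $\{x\in F:U_xf_1>0\}$ is independent by~\eqref{disjoint}. It contains each point of $F$ with probability at least $1/t$. This proves the statement about $\chi_f$.

Now start with a proper $k$-system of mass $1$, so that $\sum_iU_xf_i=1$. Choose versions of $(U_xf_i)(\omega)$ that are jointly measurable in $x$ and $\omega$. By Fubini's theorem and the countability of $O$, for almost every $\omega$ the sets $A_i=\{x:(U_xf_i)(\omega)>0\}$ cover almost all of $\overline V$, and $A_i\cap(A_i+x)$ is null for every $x\in O$. Since translation is continuous in $L^1_{\mathrm{loc}}$, the same holds for every $x\in\overline O$.

Every locally compact group has a translation-invariant lifting~\cite{IT}. This is a choice of a representative $\ell(A)$ for each measurable set $A$ modulo null sets, commuting with finite Boolean operations and with translations. The measurable sets $\ell(A_1),\dots,\ell(A_k)$ cover $\overline V$ and are independent.
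\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Scaling shows that (ii) implies (i). Suppose that (iii) fails, so that some $B_v\ne0$. Since $O$ spans $V$, the group $G(\Q)$ acts on $B_v$ through a bounded subgroup of $\mathrm{GL}(B_v)$. The image of $O$ in the dual of $B_v$ is a non-zero orbit, so it lies in an annulus $0<c\le\|x\|\le c'$. A periodic colouring by small cubes, or by small balls in the $p$-adic case, avoids these differences with finitely many colours. Pulling it back to $V$ and repeating it on each coset of $V$ shows that (i) fails.

Suppose that (iii) holds. Then $\Cay(\overline V,\overline O)$ is a loop. By Theorem~\ref{main}, some finite $F\subseteq V$ induces a graph with $\chi_f>1/\epsilon$. Choose $N$ with $NF\subseteq\Z^d$, and let $I\subseteq\Z^d$ have upper density greater than $\epsilon$. For $z$ uniform in a suitable large box, the set $\{x\in F:z+Nx\in I\}$ contains each point of $F$ with probability greater than $\epsilon$. So it is not always independent, which gives (ii).
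\end{proof}

\begin{proof}[Proof of Corollary~\ref{norm}]
The elements of norm $1$ are the rational points of a torus, and they span $L$. If only one place lies above $v$, they are bounded in $L\otimes\Q_v$, so $B_v\ne0$. Otherwise they are unbounded in every $L_w$ with $w\mid v$. To see this, take $z^{[L:\Q]}/N_{L/\Q}(z)$ with $z$ large at $w$ and close to $1$ at the other places above $v$. Then no non-zero form has a bounded orbit, so $B_v=0$. Now apply Theorem~\ref{criterion}.
\end{proof}

\section{Quadratic forms}\label{forms}

\begin{proof}[Proof of Theorem~\ref{hasse}]
By Witt's theorem, $O=\{x\in K^n:q(x)=1\}$ is an orbit of $\mathrm{SO}(q)(K)$. So it is an algebraic orbit in the $\Q$-vector space $V=K^n$. Let $O_w=\{x\in K_w^n:q(x)=1\}$. By weak approximation for quadrics, $O$ is dense in every finite product of the $O_w$. It spans $V$, since it is Zariski dense in the product of the conjugate quadrics, each of which is symmetric and spans.

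If $w\in\Sigma$, then $O_w$ is compact. Suppose that $w\notin\Sigma$ lies above $v$. Every $\Q_v$-linear form on $K_w^n$ is the trace of the $q$-inner product with some vector $y$. If the form is bounded on $O_w$, then $y$ has a bounded orbit under $\mathrm{SO}(q)(K_w)$. Scaling inside hyperbolic planes shows that $y$ is orthogonal to every isotropic vector. These vectors span, so $y=0$. Thus $B_v$ is the dual of $\bigoplus_{w\mid v,\,w\in\Sigma}K_w^n$.

Since $\Sigma$ omits at least one place, $K^n$ is dense in the restricted product of the $K_w^n$ over $w\in\Sigma$. This restricted product is therefore $\overline V$. For all but finitely many $w\in\Sigma$, the reduction of $q$ is anisotropic, and so $O_w$ consists of integral vectors. Hence $\overline O=\prod_{w\in\Sigma}O_w$. The product graph is a disjoint union of copies of $\Cay(\overline V,\overline O)$, and Theorem~\ref{main} applies.
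\end{proof}

For both applications we use the following well-known colouring. View $\Q_2^4$, with the sum of four squares, as the quaternion division algebra over $\Q_2$. All vectors of a given non-zero norm have the same valuation, and the residue field has four elements. Colouring each point by the digit in that position of its expansion in a uniformiser avoids this norm with four colours.

\begin{proof}[Proof of Theorem~\ref{quadratic}]
If $m\equiv1\pmod8$, then $\Q(\sqrt m)$ embeds in $\Q_2$. Four colours then suffice, whereas $\chi(\R^n)>4$ (see~\cite{KKV}). Otherwise, the completion above $2$ is a quadratic extension of $\Q_2$, which splits the quaternions. The sum of $n$ squares is then isotropic at every finite place, so $\Sigma$ consists of the two real places. The product of a graph with itself has the same chromatic number as the graph, so Theorem~\ref{hasse} gives the result.
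\end{proof}

\begin{proof}[Proof of Theorem~\ref{benda}]
Apply the proof of Theorem~\ref{hasse} to $q=(x_1^2+x_2^2+x_3^2)/r$. We get $\overline V=\R^3\times\Q_2^3$ and $\overline O=O_\infty\times O_2$. Reduction modulo $4$ shows that $O_2\subseteq\Z_2^3$. If $r$ is odd, then every vector in $O_2$ has odd coordinate sum, and the graph is bipartite. Suppose that $r$ is even. Four colours suffice by the colouring above. Every vector in $O_2$ has exactly one even coordinate, which divides $O_2$ into three \emph{parts}.

Let $\lambda_\infty$ and $\lambda_2$ be the probability measures on $O_\infty$ and $O_2$ that are invariant under the compact orthogonal groups. Their Fourier transforms are real, and each part has measure $1/3$. The values of $\widehat{\lambda_\infty}$ have the form $(\sin t)/t$, so they are at least $-1/3$. We claim that also $\widehat{\lambda_2}(y)\ge-1/3$. For $y\in\Z_2^3$ the value is $1$. Otherwise write $y=2^{-j}z$, with $j\ge1$ and $z\in\Z_2^3\setminus2\Z_2^3$.
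\begin{itemize}
\item If $j=1$, then the character is constant on each part, with three values $\pm1$ whose product is $1$. The average is $1$ or $-1/3$.
\item If $j=2$, choose $i$ with $z_i$ odd. Changing the sign of $x_i$ negates the character on the two parts where $x_i$ is odd. These parts contribute $0$.
\item If $j\ge3$, then $x\not\equiv z\pmod2$ on at least two parts. For each of them there is a skew-symmetric integer matrix $A$ with $z\cdot Ax$ odd throughout the part. The rotation $(I+2^{j-2}A)(I-2^{j-2}A)^{-1}$ is congruent to $I+2^{j-1}A$ modulo $2^j$. It preserves the part and negates the character there, so the part contributes $0$.
\end{itemize}
This proves the claim. It follows that the Fourier transform of $\lambda_\infty\times\lambda_2$ is at least $-1/3$.

Given a $k$-colouring, take a system of mass $1$ from Proposition~\ref{bounded}. Some $f=f_i$ has mean $\alpha\ge1/k$. The function
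\[
x\mapsto\langle U_x(f-\alpha),f-\alpha\rangle
\]
is continuous and positive definite on $\overline V$. It is at most $\alpha-\alpha^2$ at $0$, and equals $-\alpha^2$ on $\overline O$ by~\eqref{disjoint}. Integrating against $\lambda_\infty\times\lambda_2$ and applying Bochner's theorem gives $-\alpha^2\ge-(\alpha-\alpha^2)/3$. So $\alpha\le1/4$, and $k\ge4$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BeF} B.~Bekka and C.~Francini, \emph{Characters of algebraic groups over number fields}, arXiv:2002.07497.

\bibitem{BP} M.~Benda and M.~Perles, \emph{Colorings of metric spaces}, Geombinatorics \textbf{9} (2000).

\bibitem{BB} M.~Bj\"orklund and K.~Bulinski, \emph{Twisted patterns in large subsets of $\Z^N$}, Comment. Math. Helv. \textbf{92} (2017).

\bibitem{BL} J.~Bourgain and E.~Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. \textbf{233} (2003).

\bibitem{BuF} K.~Bulinski and A.~Fish, \emph{Twisted recurrence via polynomial walks}, arXiv:1706.07921.

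\bibitem{spacetime} J.~Davies, \emph{Chromatic number of spacetime}, arXiv preprint, 2023.

\bibitem{obstructions} J.~Davies, \emph{Measurable obstructions for unmeasurable colourings}, arXiv:2610.12301.

\bibitem{EF} M.~Einsiedler and A.~Fish, \emph{Rigidity of measures invariant under the action of a multiplicative semigroup of polynomial growth on $\mathbb T$}, arXiv:0804.3586.

\bibitem{EL} M.~Einsiedler and E.~Lindenstrauss, \emph{Rigidity properties for commuting automorphisms on tori and solenoids}, arXiv:2101.11120.

\bibitem{GL} S.~Goswami and C.~Liu, \emph{A uniform product-difference theorem for dense subsets of $\Z^2$}, arXiv:2609.06782.

\bibitem{Graham} R.~L.~Graham, \emph{On partitions of $\mathbb E^n$}, J. Combin. Theory Ser. A \textbf{28} (1980).

\bibitem{Host} B.~Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. \textbf{91} (1995).

\bibitem{IT} A.~Ionescu Tulcea and C.~Ionescu Tulcea, \emph{On the existence of a lifting commuting with the left translations of an arbitrary locally compact group}, Proc. Fifth Berkeley Sympos. Math. Statist. Probab., vol.~II, 1967.

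\bibitem{JN} J.~Joe and M.~Noble, \emph{A triangle-free, 4-chromatic $\Q^3$ Euclidean distance graph scavenger hunt!}, arXiv:2303.09513.

\bibitem{KKV} M.~Koshelev, A.~Kupavskii and V.~Voronov, \emph{Ordinary and measurable colorings of Euclidean three-space}, arXiv:2610.18907.

\bibitem{KK} O.~Kosheleva and V.~Kreinovich, \emph{On chromatic numbers of space-times: open problems}, Geombinatorics \textbf{19} (2009).

\bibitem{Kriz} I.~K\v{r}\'{\i}\v{z}, \emph{Large independent sets in shift-invariant graphs}, Graphs Combin. \textbf{3} (1987).

\bibitem{Madore} D.~A.~Madore, \emph{The Hadwiger-Nelson problem over certain fields}, arXiv:1509.07023.

\bibitem{OpenAI} OpenAI, \emph{The Euclidean plane is not five-colorable}, preprint, 2026.

\bibitem{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Ratner} M.~Ratner, \emph{Raghunathan's conjectures for Cartesian products of real and $p$-adic Lie groups}, Duke Math. J. \textbf{77} (1995); and \emph{On the $p$-adic and $S$-arithmetic generalizations of Raghunathan's conjectures}, Lie groups and ergodic theory (Mumbai, 1996), Tata Inst. Fund. Res., 1998.

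\bibitem{Shitov} Y.~Shitov, \emph{Counterexamples to Hedetniemi's conjecture}, Ann. of Math. \textbf{190} (2019).

\bibitem{Tomanov} G.~Tomanov, \emph{Orbits on homogeneous spaces of arithmetic origin and approximations}, Adv. Stud. Pure Math. \textbf{26} (2000).

\bibitem{Zhu} X.~Zhu, \emph{The fractional version of Hedetniemi's conjecture is true}, European J. Combin. \textbf{32} (2011).

\end{thebibliography}
\end{document}
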